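\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\pd}{\partial}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\Om}{\Omega}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\av}[1]{\langle #1\rangle}
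\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\DC}{DC}

\begin{document}

\title[MHD equilibria in prescribed toroidal domains]{MHD equilibria with nested magnetic surfaces\\ in prescribed toroidal domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every isotopy class of toroidal domains of~$\RR^3$ contains an open set of domains that admit a $C^\infty$ MHD equilibrium whose pressure surfaces are nested tori filling the domain. Every sufficiently thin tube around any closed curve lies in such an open set. The equilibria have no current sheets and satisfy the energy principle, and their pressure can be maximal on the magnetic axis. The boundary, the pressure profile and the rotational transform are all prescribed. In any finite regularity the rotational transform may be nonconstant, so that rational surfaces carry a nonzero pressure gradient. The proof combines an energy form that a magnetic well makes coercive, anisotropic estimates up to the boundary and the axis, and a Nash--Moser iteration.
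\end{abstract}

\maketitle

\section{Introduction}

The magnetic field $B$ and the pressure $P$ of an ideal plasma at rest in a smooth toroidal domain $\Om\subset\RR^3$ solve the \emph{fixed boundary problem}
\begin{equation}\label{MHD}
\begin{aligned}
B\times\curl B+\nabla P&=0\,, &\Div B&=0 &&\text{in }\Om\,,\\
B\cdot \mathbf n&=0\,, & P&=0 &&\text{on }\pd\Om\,,
\end{aligned}
\end{equation}
where $\mathbf n$ is the unit normal. In the theory of magnetic confinement, following Kruskal and Kulsrud~\cite{KK}, one is given the domain, and also the pressure and the rotational transform as functions of the magnetic flux. One then looks for a solution whose pressure surfaces are nested tori. Grad~\cite{Grad} observed that each rational surface imposes a solvability condition, and argued that such solutions should not be expected without symmetry.

The known existence results without axial symmetry are of three kinds. First, Lortz~\cite{Lortz} found equilibria with closed field lines in mirror-symmetric domains. Second, one can allow current sheets. Bruno and Laurence~\cite{BL} constructed equilibria with piecewise constant pressure in nearly axisymmetric domains. Enciso, Luque and Peralta-Salas~\cite{ELP} did so in certain enlargements of any analytic domain that satisfies a nondegeneracy condition, which they verified for tubes of almost every small thickness around a generic curve. Third, smooth counterexamples to Grad's conjecture have recently been found by G\'omez-Serrano, Liehr and Taylor~\cite{GLT} and by Landreman~\cite{La}; see also~\cite{ICL,LS}. Starting from the axisymmetric solutions of~\cite{PS}, Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas~\cite{EPP} obtained counterexamples of every knot type. These are smooth when the rotational transform is constant, and of any prescribed finite regularity otherwise.

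In all these counterexamples the domain is an outcome of the construction. They leave open whether the domains that carry smooth equilibria with nested surfaces are exceptional. The formal low-shear expansions of Weitzner~\cite{We}, in which the resonant harmonics of the boundary cannot be chosen freely, might suggest that they are. In this paper we show that they are not: we solve the problem with prescribed boundary and prescribed profiles in open sets of domains of every knot type.

\subsection{Nested equilibria}

Let $\TT:=\RR/2\pi\ZZ$ and $M:=\{y\in\RR^2:|y|\le1\}\times\TT$. We denote the points of $M$ by $(y,z)$ and the polar coordinates of $y$ by $(r,\theta)$, and we set $\psi:=r^2/2$. By \emph{profiles} we mean two functions $p,\iota\in C^\infty([0,\frac12])$ such that $p(\frac12)=0$ and $p'$ has no zeros. We regard them as functions on $M$ through $\psi$, and put
\[
L:=\pd_z+\iota(\psi)\,\pd_\theta\,.
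\]

\begin{definition}\label{D.nested}
A \emph{nested equilibrium} of class $C^k$ in $\Om$ with profiles $(p,\iota)$ is a solution of~\eqref{MHD} of the form
\[
B=\Psi_*\big(L/|\det D\Psi|\big)\,,\qquad P=p(\psi)\circ\Psi^{-1}\,,
\]
where $\Psi:M\to\overline\Om$ is a $C^{k+1}$ diffeomorphism. It is \emph{stable} if there is $c_0>0$ such that, for every smooth field $\xi$ tangent to $\pd\Om$ and $B_\xi:=\curl(\xi\times B)$,
\begin{equation}\label{dW}
\int_\Om\Big(|B_\xi|^2-\xi\cdot(\curl B\times B_\xi)+(\xi\cdot\nabla P)\Div\xi\Big)\ge c_0\int_\Om\Big(|B_\xi|^2+(\xi\cdot\nabla P)^2\Big)\,.
\end{equation}
\end{definition}

The field of a nested equilibrium has no zeros. Its pressure has a transversally nondegenerate extremum on a core curve, which is a maximum if $p'<0$. The other level sets are tori, with toroidal flux $2\pi\psi$ and rotational transform $\iota(\psi)$. Condition~\eqref{dW} is a strict form of the energy principle of Bernstein, Frieman, Kruskal and Kulsrud~\cite{BFKK}, without the nonnegative compressibility term.

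We write $x\in\DC(\delta)$ if $|mx-n|\ge\delta m^{-2}$ for all integers $m\ge1$ and $n$. We call $x$ \emph{Diophantine} if this holds for some $\delta>0$, as it does for almost every $x$.

\subsection{Statement of the main results}

Let $\gamma:\TT\to\RR^3$ be any smooth closed embedded curve, rescaled so that it is parametrized by arc length. Rotating a parallel frame at a constant rate, we get a periodic orthonormal normal frame $(e_1,e_2)$ for which $\tau:=e_1'\cdot e_2$ is constant. The tube of radius $\ep$ around $\gamma$ is the image of
\[
\Psi_\ep(y,z):=\gamma(z)+\ep y_1e_1(z)+\ep y_2e_2(z)\,.
\]
Let $\kappa_j:=\gamma''\cdot e_j$, write $\kappa_1+i\kappa_2=\sum_n\hat\kappa_ne^{inz}$, and define
\[
\cW_\gamma(x):=(x+\tau)^2-\sum_{n\in\ZZ}\frac{x+n+2\tau}{x-n}\,|\hat\kappa_n|^2\,,\qquad x\in\RR\setminus\ZZ\,.
\]
\emph{For every curve, the continuous function $\cW_\gamma$ takes both signs.} Indeed, it has a simple pole at each $n$ with $(n+\tau)\hat\kappa_n\ne0$. If there is no such $n$, it equals $(x+\tau)^2-\sum|\hat\kappa_n|^2$, and the sum is positive. Hence, whatever $\gamma$ and $p$ are, the hypothesis of the next theorem holds for a set of values $\iota_0$ of positive measure.

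\begin{theorem}[Equilibria in thin domains]\label{T.main}
For each $k\ge1$ there are integers $m,N$ with the following property. Let $\gamma$ be as above, $p$ a pressure profile, and $\iota_0$ a Diophantine number with $p'\,\cW_\gamma(\iota_0)>0$. Fix a small enough $s>0$. Then, for all small enough $\ep>0$, the following holds. Let $\Psi:M\to\RR^3$ be any smooth embedding and $\iota$ any smooth function such that
\begin{equation}\label{close}
\|\Psi-\Psi_\ep\|_{C^m}+\|\iota-\iota_0\|_{C^m}<\ep^N\,,\qquad \iota(0),\ \iota(\tfrac12)\in\DC(\ep)\,.
\end{equation}
Then the domain $\Psi(M)$ admits a stable nested equilibrium of class $C^k$ with profiles $(s\ep^{-2}p,\iota)$. If $\iota$ is constant, this equilibrium is $C^\infty$ up to the boundary.
\end{theorem}

\begin{remark}
The factor $\ep^{-2}$ comes from the normalization of the flux. The equivalent solution $(\ep^2B,\ep^4P)$ has a field of size~$1$ and a pressure of size $s\ep^2$. The arithmetic condition in~\eqref{close} concerns only the axis and the boundary; it holds, for instance, if $\iota(0)=\iota(\frac12)=\iota_0$. When $\iota$ is not constant there are infinitely many rational surfaces, and $\nabla P\neq0$ on all of them.
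\end{remark}

Thinness is only used to find a starting point. Our second result applies to domains of any shape.

\begin{theorem}[Persistence of stable equilibria]\label{T.open}
There is an integer $m$ with the following property. Let $\Psi$ define a smooth stable nested equilibrium with profiles $(p,\iota)$, where $\iota$ is a Diophantine constant. If a smooth embedding $\tilde\Psi$ and a profile $\tilde p$ are close enough to $\Psi$ and $p$ in $C^m$, then $\tilde\Psi(M)$ admits a smooth stable nested equilibrium with profiles $(\tilde p,\iota)$.
\end{theorem}

A toroidal domain is isotopic to the thin tubes around its core. Thus Theorem~\ref{T.main}, with $p'<0$ and $\iota=\iota_0$, gives the following.

\begin{corollary}
There is an integer $m$ such that every isotopy class of smooth toroidal domains contains a nonempty $C^m$-open set of domains, each of which admits a stable $C^\infty$ nested equilibrium with $P>0$ in the interior.
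\end{corollary}

In the setting of the thin tubes of~\cite{ELP}, we therefore remove the current sheets, the analyticity and genericity of the curve, the exceptional thicknesses and the enlargement of the domain. Compared with~\cite{EPP}, we prescribe the domain itself rather than its knot type, and we prescribe the pressure profile.

We do not know whether \emph{every} toroidal domain, or every domain that is nondegenerate in the sense of~\cite{ELP}, admits a nested equilibrium. Unlike~\cite{EPP}, where no boundary condition is imposed, we need an arithmetic assumption on~$\iota$. We do not address the free boundary problem.

\subsection{Strategy of the proof}

We keep $L$ and $p$ fixed on $M$ and correct $\Psi$ by diffeomorphisms of $M$, so the domain never changes. Up to a quadratic error, as in Zehnder~\cite{Ze}, the linearized force is given by a symmetric form in the variations of the field and of the flux function. The variation of the flux function is controlled by the \emph{magnetic well} term of stability theory~\cite{Me,LJ}, whose leading coefficient in a thin tube is proportional to $p'\cW_\gamma$. This gives an $L^2$ estimate without small divisors. For a round circle $\cW_\gamma(\iota)=\iota^2-1$, and our sign condition is Mercier's classical criterion for a shearless tokamak.

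The closest earlier argument is that of~\cite{EPP}. It also transports a fixed field, uses a coercive form in the field variation and the radial displacement, and runs a Nash--Moser scheme with quadratic error, with a small shear costing infinite regularity. There the cross section is extended to a sphere in order to avoid boundary conditions.

Our main task is to solve the boundary value problem, which is not elliptic. The energy estimate controls only derivatives tangent to the boundary and to the axis. We show that a transverse derivative can be traded for finitely many tangent ones, and this is the step of the linear theory that needs the Diophantine conditions. We then iterate in norms that give transverse derivatives a larger weight, as is done for characteristic hyperbolic problems~\cite{Se}.

\subsection{Organization of the paper}

Section~\ref{S.form} introduces the energy form. In Section~\ref{S.proof} we derive the main theorems from two technical statements. The first turns stable approximate equilibria into exact ones and is proved in Sections~\ref{S.lin} and~\ref{S.NM}. The second provides approximate equilibria in thin tubes and is proved in Section~\ref{S.tubes}. Two appendices contain the smoothing operators and a div--curl estimate.

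\section{The force operator and its energy form}\label{S.form}

From now on $\nabla$, $\Div$, $\Delta$ and $\rot\xi:=\pd_1\xi_2-\pd_2\xi_1$ act in the variable $y$. Maps $M\to\RR^2$ are viewed as \emph{horizontal} vector fields. We write $\xi^\perp:=(-\xi_2,\xi_1)$ and, for a $1$-form, $\alpha_y:=(\alpha(\pd_1),\alpha(\pd_2))$. Integrals and the $L^2$ norm $\|\cdot\|$ refer to $\mu:=dy_1\wedge dy_2\wedge dz$. The torus $\TT^2$ acts on $M$ by translating $\theta$ and $z$. We denote by $\av f$ the average in both angles and by $\av f_\theta$ the average in $\theta$. Primes are derivatives in $\psi$.

Let $g$ be a metric on $M$ with volume form $J\mu$, and set
\[
\beta:=i_L\mu=d\psi\wedge(d\theta-\iota\,dz)\,,\qquad G:=g/J\,,\qquad j:=d(GL)\,,
\]
where $GL:=G(L,\cdot)$. The field $B=L/J$ is divergence-free for $g$ and tangent to $\pd M$, and its dual form is $GL$. We define the \emph{force}
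\[
F=F(g):=i_Lj-J\,dp\,.
\]
If $g$ is the pullback of the Euclidean metric by $\Psi$, then $\Psi$ defines a nested equilibrium exactly when $F=0$. Since $F(L)=0$, the form $F$ is determined by $F_y$. With $\sigma:=j(\pd_1,\pd_2)$ we have
\begin{equation}\label{rotF}
\av{F_y\cdot y^\perp}=\av{j(\pd_z,\pd_\theta)}=0\,,\qquad \rot F_y=L\sigma+p'\pd_\theta J\,.
\end{equation}
The first identity holds because $j$ is exact. The second holds because the flow of $L$ permutes the disks $\{z=\text{const}\}$ preserving their area form.

Let $\cX$ be the space of smooth horizontal fields tangent to $\pd M$. For $\xi\in\cX$ put
\[
q:=[\xi,L]\,,\quad D:=\Div\xi\,,\quad h:=y\cdot\xi\,,\quad Q:=q+DL\,,\quad U(\xi):=(q,D,h)\,,
\]
with a subscript $\xi$ when needed. The field $q$ is horizontal, and
\begin{equation}\label{constr}
y\cdot q=-Lh\,,\qquad \Div q=-LD\,,\qquad \av h=\int_0^\psi\av D\,d\psi\,.
\end{equation}
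The form $\eta_\xi:=i_\xi\beta=\xi^\perp\cdot dy-\iota h\,dz$ pulls back to zero on $\pd M$, and $d\eta_\xi=\cL_\xi\beta=i_Q\mu$.

\begin{lemma}\label{L.hel}
The symmetric form $\cH(\xi,\zeta):=\int\eta_\zeta\wedge d\eta_\xi$ on $\cX$ satisfies, with an absolute constant,
\[
|\cH(\xi,\zeta)|\le C\big(\|D_\zeta\|\|Q_\xi\|+\|D_\xi\|\|Q_\zeta\|\big)\,.
\]
\end{lemma}

\begin{proof}
On each disk write $\zeta=\nabla\phi_1+\nabla^\perp\phi_2$, with $\pd_r\phi_1=\phi_2=0$ on the boundary. Then $\|\nabla\phi_1\|\le C\|D_\zeta\|$ and
\[
\eta_\zeta+d\phi_2=\nabla^\perp\phi_1\cdot dy+\phi_3\,dz\,,
\]
where $\phi_3:=\pd_z\phi_2-\iota h_\zeta$ vanishes on $\pd M$. Taking the differential, the $y$-component of $Q_\zeta$ is $-\nabla^\perp\phi_3-\nabla\pd_z\phi_1$. This sum is orthogonal in $L^2$, so $\|\phi_3\|\le C\|Q_\zeta\|$ by the Poincar\'e inequality. It remains to note that adding $d\phi_2$ to $\eta_\zeta$ does not change $\cH$, and that $dz(Q_\xi)=D_\xi$.
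\end{proof}

Let $\la:=\av\sigma$, and let $\la_0$ be its value on the axis. Define $\chi$ by
\[
p'\pd_\theta\chi=\av\sigma_\theta-\sigma\,,\qquad \pd_z\av\chi_\theta=\av J_\theta-\av J\,,\qquad\av\chi=0\,,
\]
and set
\begin{equation}\label{Wc}
W:=p'\big(\av J\,dz+d\chi\big)-(\la-\la_0)(d\theta-\iota\,dz)\,,\qquad c:=p'\av J'+(\la-\la_0)\iota'\,.
\end{equation}
These objects are smooth on $M$, because $r^2d\theta$ is smooth and an invariant function that vanishes on the axis is divisible by $r^2$; see~\eqref{divide}. No small divisors occur in their definition. In particular, the \emph{coefficients}
\[
\Gamma:=(G,W,c,\la_0)\in C^0
\]
and the force $F\in C^0$ are locally Lipschitz functions of $(g,p,\iota)\in C^4$. The Lipschitz constants are polynomial in the $C^4$ norms of $g,g^{-1},p,\iota$ and in $\|1/p'\|_{C^0}$. The term $p'\av J'$ is the magnetic well.

We will use the operator
\begin{equation}\label{opA}
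\cA\xi:=i_Ld(GQ+hW)+\big(W(Q)+ch\big)\,d\psi+\la_0\,i_Q\beta\,,
\end{equation}
which satisfies $(\cA\xi)(L)=0$. For any $1$-form $\alpha$ and $\zeta\in\cX$, Stokes' theorem gives $\int d\alpha(L,\zeta)=\int d\alpha\wedge\eta_\zeta=\int\alpha(Q_\zeta)$. Hence $\int(\cA\xi)(\zeta)$ equals the \emph{energy form}
\[
\cQ(\xi,\zeta):=\int\Big(G(Q_\xi,Q_\zeta)+h_\xi W(Q_\zeta)+h_\zeta W(Q_\xi)+c\,h_\xi h_\zeta\Big)-\la_0\cH(\xi,\zeta)\,.
\]
By Lemma~\ref{L.hel}, $\cQ$ is an $L^2$-bounded form in $U(\xi)$ and $U(\zeta)$.

\begin{lemma}\label{L.lin}
The derivative of $F$ in the direction $\cL_\xi g$ satisfies
\[
\|F'(g)\cL_\xi g+\cA\xi\|_{C^0}\le C\|F\|_{C^1}\|\xi\|_{C^1}\,,
\]
where $C$ is polynomial in $\|p\|_{C^2}$, $\|1/p'\|_{C^0}$ and $\|\iota\|_{C^1}$. A nested equilibrium is stable if and only if $\cQ(\xi,\xi)\ge c_0\|U(\xi)\|^2$ on $\cX$ for some $c_0>0$.
\end{lemma}

\begin{proof}
The $1$-form $F/J$ depends naturally on $(g,\beta,p)$. Differentiating along the flow of $\xi$, with $\cL_\xi\beta=i_Q\mu$ and $\cL_\xi p=p'h$, we get
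\[
F'(g)\cL_\xi g=-\cA_0\xi+\cL_\xi F+(\Div\xi)F\,,\qquad \cA_0\xi:=i_Ld(GQ)+i_Qj-J\,d(p'h)\,.
\]
Put $e_0:=\av J+L\chi-J$ and $\mathcal E:=j-\la_0\beta+d\psi\wedge W$. From~\eqref{Wc},
\[
W(L)=p'(J+e_0)\,,\qquad i_LdW=-\big(c+p''(J+e_0)\big)\,d\psi\,.
\]
Together with $Q\psi=-Lh$, these identities give
\[
\cA_0\xi-\cA\xi=e_0\,d(p'h)+i_Q\mathcal E\,.
\]
By~\eqref{rotF}, $p'\pd_\theta e_0=\av{\rot F_y}_\theta-\rot F_y$, while $\av{e_0}_\theta=0$. The form $\mathcal E$ is determined by $i_L\mathcal E=F-e_0\,dp$ and by $\mathcal E(\pd_1,\pd_2)=\av\sigma_\theta-\la$. The latter function has zero mean in $z$, and its $z$-derivative is $\av{\rot F_y}_\theta$. Thus $|e_0|+|\mathcal E|\le C\|F\|_{C^1}$, and the estimate follows.

If $F=0$, then $\cA=\cA_0$, so
\[
\cQ(\xi,\xi)=\int\big(G(Q,Q)+j(Q,\xi)+p'h\Div(J\xi)\big)\,.
\]
As $B_\xi=-Q/J$, this is the left-hand side of~\eqref{dW}. Adding $\phi B$ to $\xi$ leaves $B_\xi$ and $\xi\cdot\nabla P$ unchanged, and changes the integrand on the left of~\eqref{dW} by the derivative of $\phi\,(\xi\cdot\nabla P)$ along $B$. So it suffices to test~\eqref{dW} on horizontal fields.
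\end{proof}

\section{Fixed boundary equilibria: proof of Theorems~\ref{T.main} and~\ref{T.open}}\label{S.proof}

Both theorems rest on the following result, proved in Section~\ref{S.NM}.

\begin{theorem}\label{T.NM}
For each $k\ge1$ there are integers $m\ge4$ and $N$ with the following property. Let $A\ge2$, let $g$ be a smooth metric on $M$ and let $(p,\iota)$ be profiles. Assume that
\begin{gather}
\|g\|_{C^m}+\|g^{-1}\|_{C^m}+\|p\|_{C^m}+\|1/p'\|_{C^0}\le A\,,\label{H0}\\
\|\iota\|_{C^m}\le A\,,\qquad \iota(0),\ \iota(\tfrac12)\in\DC(1/A)\,,\label{H1}\\
\cQ(\xi,\xi)\ge A^{-1}\|U(\xi)\|^2\quad\text{for all }\xi\in\cX\,,\label{H2}\\
\|F(g)\|_{C^0}+\|\iota'\|_{C^0}\le A^{-N}\,.\label{H3}
\end{gather}
Then there is a $C^{k+1}$ diffeomorphism $\Phi$ of $M$ such that $F(\Phi^*g)=0$, and $\Phi^*g$ satisfies~\eqref{H2} with $2A$ in place of $A$. If $\iota$ is constant, $\Phi$ is $C^\infty$.
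\end{theorem}

If $g$ is induced by an embedding $\Psi$, then $\Psi\circ\Phi$ has the same image as $\Psi$ and, by Lemma~\ref{L.lin}, defines a stable nested equilibrium.

\begin{proof}[Proof of Theorem~\ref{T.open}]
For the given equilibrium $F=0$ and $\iota'=0$, and \eqref{H0}--\eqref{H2} hold for some $A$. By the continuity of $\Gamma$ and $F$, all four hypotheses hold with $2A$ in place of $A$ when $(\tilde\Psi,\tilde p)$ is close to $(\Psi,p)$ in $C^{m+1}$.
\end{proof}

For thin tubes we need approximate solutions, which are built in Section~\ref{S.tubes}.

\begin{proposition}\label{P.tubes}
Let $\gamma,p,\iota_0$ be as in Theorem~\ref{T.main} and let $s>0$ be small enough. For each $n$ and all small $\ep$ there is a smooth diffeomorphism $\Phi_\ep$ of $M$, with $\Phi_\ep-\mathrm{id}=O(\ep)$ in every $C^m$, with the following properties. The metric induced by $\Psi_\ep\circ\Phi_\ep$ and the profiles $(s\ep^{-2}p,\iota_0)$ satisfy $F=O(\ep^n)$ and $\la_0=O(1)$. Moreover, at each point of $M$ and for all $(q,D,h)\in\RR^4$, with $Q=q+DL$,
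\begin{equation}\label{pointwise}
G(Q,Q)+2hW(Q)+ch^2\ge\tfrac14\big(|q|^2+\ep^{-2}D^2\big)+2\ep^3h^2\,.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{T.main}]
Let $m_0,N_0$ be the integers of Theorem~\ref{T.NM}. Take $m:=m_0+1$, $A:=\ep^{-3}$ and $n:=3N_0+1$. Consider the metric $g$ induced by $\Psi\circ\Phi_\ep$ and the profiles $(s\ep^{-2}p,\iota)$.

The norms in~\eqref{H0} are $O(\ep^{-2})$, so~\eqref{H0} and~\eqref{H1} hold. By~\eqref{close}, $\Gamma$ and $F$ differ from those of Proposition~\ref{P.tubes} by $O(\ep^{N-N_1})$, with $N_1$ an absolute constant. If $N$ is large in terms of $N_0$, we obtain~\eqref{H3}, and also~\eqref{pointwise} with its right-hand side halved. Finally, Lemma~\ref{L.hel} gives
\[
|\la_0\cH(\xi,\xi)|\le C\ep\big(\|q\|^2+\ep^{-2}\|D\|^2\big)\,.
\]
Hence~\eqref{H2} holds for small $\ep$, and Theorem~\ref{T.NM} applies.
\end{proof}

\section{Solving the linearized problem}\label{S.lin}

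In this section and the next, $C$ denotes a constant bounded by a power of $A$. The exponent, and the number $m$ of derivatives used in \eqref{H0}--\eqref{H1}, depend only on the orders of differentiation involved.

The vector fields
\[
Z_1:=\pd_\theta\,,\qquad Z_2:=\pd_z\,,\qquad Z_3:=(1-r^2)\,y\cdot\nabla
\]
commute and are tangent to $\pd M$ and to the axis. They act componentwise on vectors and forms. Put $\rho:=Z_3\psi=r^2(1-r^2)$. We will use the elementary identities
\begin{gather}
\rho\nabla f=(Z_3f)\,y+(1-r^2)(Z_1f)\,y^\perp\,,\label{id1}\\
\nabla(y\cdot\xi)=\xi+(\Div\xi)\,y+(\pd_\theta\xi)^\perp\,.\label{id2}
\end{gather}
A \emph{word} is an operator $X=\pd_y^aZ^b$, with multi-indices $a,b$. Its \emph{weight} is $|X|:=5|a|+|b|$. Since $[\pd_i,Z_l]$ is a smooth combination of $\pd_1$ and $\pd_2$, reordering the letters of a word only produces terms of lower weight. For $\La\ge1$ we set
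\[
|f|_{S,\La}:=\max_{|X|\le S}\La^{-|X|}\|Xf\|_{C^0}\,.
\]
The basic properties of these norms are listed in Appendix~\ref{A.norms}. We fix $d:=25$.

\begin{proposition}\label{P.lin}
Let $S\ge10$ and $\La\ge1$. Let $g$ be smooth, and assume \eqref{H1}, \eqref{H2}, $G\ge1/A$ and $|\Gamma|_{S+d,\La}\le A$. Let $f:M\to\RR^2$ be smooth, with $\av{f\cdot y^\perp}=0$. There is a constant $C$ such that, if $\|\iota'\|_{C^0}\le1/C$, the equation $(\cA\xi)_y=f$ has a horizontal $C^2$ solution tangent to $\pd M$ with
\[
|\xi|_{S,\La}\le C\La^d|f|_{S+d,\La}\,.
\]
This solution does not depend on $S$ or $\La$.
\end{proposition}

The proof takes the rest of the section. We put $E:=\La^5|f|_{S+d,\La}$, and all words below have weight at most $S+d-5$.

\subsection{The weak solution}

The operators $T_i\xi:=[Z_i,\xi]+(\Div Z_i)\xi$ commute and preserve $\cX$. The first two generate the action of $\TT^2$ on vector fields. By~\eqref{id2} and the definition of $q$,
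\begin{equation}\label{T12}
T_1\xi=Dy^\perp-\nabla^\perp h\,,\qquad T_2\xi=-q-\iota\,T_1\xi+\iota'h\,y^\perp\,.
\end{equation}
In particular,
\begin{equation}\label{meanrot}
\av{\rot q}=\av{\rot(\iota'h\,y^\perp)}\,.
\end{equation}

By hypothesis, the average of the field $f$ under $\TT^2$ is radial, so it is a gradient. Taking primitives in $\theta$ and $z$, we can therefore write $f=\nabla f_0+T_1f_1+T_2f_2$. Integrating by parts and using~\eqref{T12} and $h_\zeta|_{\pd M}=0$, we get
\[
\int f\cdot\zeta=\int\hat f\cdot U(\zeta)\quad\text{for }\zeta\in\cX\,,\qquad |\hat f|_{S+d-5,\La}\le CE\,.
\]
Let $\cU$ be the closure of $U(\cX)$ in $L^2$. We regard $\cQ$ and $\cH$ as forms on $\cU$. By~\eqref{H2} there is a unique $U=(q,D,h)\in\cU$ with $\cQ(U,V)=\int\hat f\cdot V$ for all $V\in\cU$. It satisfies \eqref{constr} and~\eqref{meanrot} in the sense of distributions. We claim that
\begin{equation}\label{claim}
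\|XU\|\le CE\La^{|X|}\qquad\text{for every word }X\,.
\end{equation}

\subsection{Tangential derivatives}

We first prove~\eqref{claim} for $X=Z^b$. A direct computation, using $[Z_i,L]=(Z_i\iota)\pd_\theta$, gives
\begin{gather*}
h_{T_i\xi}=Z_ih\,,\qquad D_{T_i\xi}=Z_iD+(\Div Z_i)D\,,\\
q_{T_i\xi}=T_iq+(Z_i\iota)(Dy^\perp-\nabla^\perp h)-(Z_i\iota)'h\,y^\perp\,.
\end{gather*}
Here $Z_1\iota=Z_2\iota=0$ and $Z_3\iota=\rho\iota'$. By~\eqref{id1}, $U(T_i\xi)=\cT_iU(\xi)$ with
\begin{equation}\label{cT}
\cT_i=Z_i+\iota'\mathcal N_i+(\text{a smooth matrix})\,.
\end{equation}
The operator $\mathcal N_i$ is a fixed combination of $Z_1$ and $Z_3$, which acts only on $h$ and takes values in the $q$-component.

To justify the energy estimates we use a regularization, in the spirit of~\cite{KN}. Let $\cU^+$ be the completion of $U(\cX)$ for the norm $\|U\|+\|Z_1h\|+\|Z_3h\|$. For $0<\nu\le1$, let $U_\nu\in\cU^+$ solve the weak problem for the form
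\[
\cQ_\nu(\xi,\zeta):=\cQ(\xi,\zeta)+\nu\int\big(Z_1h_\xi\,Z_1h_\zeta+Z_3h_\xi\,Z_3h_\zeta\big)\,.
\]
For $t\in\RR^3$, let $\Xi_t$ be the time-one flow of $t\cdot Z$. The group generated by the $T_i$ is $\xi^t:=(\det D\Xi_t)\,\Xi_t^*\xi$. One has $h_{\xi^t}=h_\xi\circ\Xi_t$ and
\[
(\Xi_t)_*\eta_{\xi^t}=\eta_\xi+\delta_t\,h_\xi\,dz\,,\qquad \delta_t:=\iota-\iota\circ\Xi_{-t}\,.
\]
Consequently,
\begin{equation}\label{Ht}
\cH(\xi^t,\zeta^t)=\cH(\xi,\zeta)+\int\delta_t\,(h_\xi D_\zeta+h_\zeta D_\xi)\,.
\end{equation}
The function $\delta_t/\rho$ is smooth in $(t,y)$. Hence, by~\eqref{id1}, the group acts boundedly on $\cU^+$. Changing variables by $\Xi_t$, we also see that $\cQ_\nu(\xi^t,\zeta^t)$ is a family of bounded coercive forms on $\cU^+$ that is smooth in $t$ in the operator norm. Likewise, $\int\hat f\cdot U(\zeta^t)$ is a smooth family of functionals. The solution of the corresponding weak problem is $U_\nu^{-t}$, which is therefore smooth in $t$. Thus $\cT^bU_\nu\in\cU^+$ for all $b$. Looking first at the components $h$ and $D$ and then at $q$, we conclude that $Z^bU_\nu\in L^2$ for all $b$.

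Now adjoin to $U_\nu$ the two components $\sqrt\nu Z_1h$ and $\sqrt\nu Z_3h$, on which $\cT_i$ acts as $Z_i$, and call the result $\tilde U$. Then $\cQ_\nu+\la_0\cH$ is the $L^2$ form of a matrix with norm $|\cdot|_{S+d,\La}$ at most $C$. Set
\[
n_w:=\sum_{|b|=w}\|Z^b\tilde U\|\,,\qquad R_w:=E\La^w+\sum_{l<w}\La^{w-l}n_l\,.
\]
For $|b|=w$ we test the equation with $(-1)^w\cT^{2b}U_\nu$ and move $w$ factors across. There are no boundary terms. By~\eqref{cT}, both $\cT^b$ and $(-1)^w(\cT^b)^*$ equal $Z^b$, up to terms of order $w$ with coefficients $O(\|\iota'\|_{C^0})$ and terms of lower order. For $\cH$ we use the derivative of~\eqref{Ht} at $t=0$. The resulting errors are bilinear in $(h,D)$ and contain at most $2w-1$ derivatives, which we distribute evenly by parts. Therefore~\eqref{H2} yields
\[
n_w^2\le C(n_w+R_w)\big(\|\iota'\|_{C^0}\,n_w+R_w\big)\,.
\]
If $\|\iota'\|_{C^0}$ is small, this gives $n_w\le CR_w$. By induction $n_w\le CE\La^w$, uniformly in $\nu$. As $\nu\to0$, $U_\nu$ converges weakly to $U$, and~\eqref{claim} follows for $X=Z^b$.

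\subsection{Transverse derivatives}

We argue by induction on the weight. Let $w\ge5$ and assume~\eqref{claim} for $|X|<w$. We say that a distribution $u$ has \emph{order} $l$ if
\[
\|Xu\|\le CE\La^{|X|+l}\qquad\text{whenever }|X|+l<w\,.
\]
We say that it is \emph{good} if $\|Xu\|\le CE\La^{|X|+5}$ whenever $|X|\le w-5$. Thus $U$, $f$ and $\nabla f$ have order $0$, and each $Z_i$ raises the order by one. Both notions are preserved by averaging and by multiplication by the coefficients. Distributions of order at most $4$ are good, and so are the products $(\nabla\Gamma)U$. To close the induction it suffices to prove that $\nabla U$ is good.

The Diophantine conditions enter through the following observation:
\begin{equation}\label{trade}
\text{if $Lu$ has order $2$ and $\rho u$ has order $1$, then $u-\av u$ has order $4$.}
\end{equation}
Indeed, let $L_0:=\pd_z+\iota(0)\pd_\theta$ and $L_1:=\pd_z+\iota(\frac12)\pd_\theta$. Then
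\begin{align*}
L_0\big((1-r^2)u\big)&=(1-r^2)Lu-\frac{\iota-\iota(0)}{r^2}\,\pd_\theta(\rho u)\,,\\
L_1(r^2u)&=r^2Lu-\frac{\iota-\iota(\frac12)}{1-r^2}\,\pd_\theta(\rho u)\,.
\end{align*}
The quotients are smooth, so both right-hand sides have order~$2$. On the nonconstant mode $e^{i(l\theta+nz)}$, the inverses of $L_0$ and $L_1$ are bounded by $A(1+l^2)$. These modes are orthogonal for the $\TT^2$-invariant seminorms $\|\nabla^iZ^b\cdot\|$. So the inverses raise the order by at most two, which proves~\eqref{trade}. If moreover $\nabla Lu$ has order $2$ and $\nabla(\rho u)$ has order $1$, the same argument shows that $\nabla(u-\av u)$ has order~$4$.

\smallskip
\emph{The component $h$.} By~\eqref{constr} and by~\eqref{id2} applied to $q$,
\[
\nabla Lh=-q+(LD)\,y-(\pd_\theta q)^\perp\,,\qquad\nabla\av h=\av D\,y\,.
\]
These have order $1$, and so does $\nabla(\rho h)$ by~\eqref{id1}. Hence $\nabla h$ is good.

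\smallskip
\emph{Use of the equation.} The quantities $\alpha:=GQ+hW$ and $\vartheta:=W(Q)+ch$ have order $0$. By~\eqref{opA} and Cartan's formula,
\[
(\cL_L\alpha)_y-\nabla(\alpha(L))+\vartheta\,y+\la_0q^\perp=f\,.
\]
Thus $\nabla(\alpha(L))$ has order $1$. It follows that $\Theta:=G(Q,L)=\alpha(L)-hW(L)$ has a good gradient. Applying $\rot$ to the equation, as in~\eqref{rotF}, we find that
\[
L\rot\alpha_y=\rot f+\pd_\theta\vartheta+\la_0LD
\]
has order $1$. So does $\rho\rot\alpha_y$, by~\eqref{id1}. By~\eqref{trade}, $\rot\alpha_y-\av{\rot\alpha_y}$ is good.

\smallskip
\emph{The components $q$ and $D$.} We have
\begin{equation}\label{Schur}
D=\frac{\Theta-G(q,L)}{G(L,L)}\,,\qquad \alpha_y=\hat Gq+\frac{\Theta\,(GL)_y}{G(L,L)}+hW_y\,.
\end{equation}
Here $\hat G$ is the symmetric $2\times2$ matrix of the form
\[
G(q,q)-\frac{G(q,L)^2}{G(L,L)}=\min_{t\in\RR}G(q+tL,q+tL)\ge\frac{|q|^2}C\,.
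\]
In view of \eqref{constr}, \eqref{meanrot} and the preceding steps, the three functions
\[
\Div q\,,\qquad\av{\rot q}\,,\qquad\rot(\hat Gq)-\av{\rot(\hat Gq)}
\]
are good. Let $5(n+1)+|b|=w$, and apply Lemma~\ref{L.divcurl} to $Z^bq$. The operator $Z^b$ commutes with averaging. In its commutators with $\Div$, $\rot$ and $\hat G$, the field $q$ receives fewer than $|b|$ tangential derivatives. These terms, and the remaining terms in the lemma, are bounded by the induction hypothesis. We obtain $\|\nabla^{n+1}Z^bq\|\le CE\La^w$. So $\nabla q$ is good, and by~\eqref{Schur} so is $\nabla D$. This proves~\eqref{claim}.

\subsection{Conclusion of the proof}

By the Sobolev embedding, $|U|_{S+10,\La}\le C\La^{10}E$ and $U\in C^4$. We recover $\xi$ as follows. Its average under $\TT^2$ is defined to be $\av h\,y/r^2$. Its remaining part is obtained from the expressions~\eqref{T12} for $T_1\xi$ and $T_2\xi$ by taking zero-mean primitives in $\theta$ and $z$. Since $\av h$ vanishes on the axis by~\eqref{constr}, Appendix~\ref{A.norms} gives $\xi\in C^2$ and $|\xi|_{S,\La}\le C\La^{20}E$.

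Applied to $U(\zeta)$ with $\zeta\in\cX$, this procedure returns $\zeta$ up to a field $\phi(\psi)y^\perp$, on which $U(\cdot)$ vanishes. By density $U(\xi)=U$, so $(\cA\xi)_y=f$.

Finally, all elements of $\cU$ satisfy $\int D=0$, and $\int d\phi(Q)=0$ for every $\phi\in C^\infty(M)$. On $\pd M$ this gives $\av h=0$ and $Lh=-y\cdot q=0$. As $\iota(\frac12)$ is irrational, $h=0$ on $\pd M$. Proposition~\ref{P.lin} is proved.\qed

\section{The Nash--Moser iteration: proof of Theorem~\ref{T.NM}}\label{S.NM}

We adapt Moser's scheme~\cite{Mo} to the weighted norms. For $u\in\cX$ put
\begin{equation}\label{chart}
\vp_u:=\frac{y+u}{\sqrt{1+|u|^2}}\,,\qquad\Phi_u(y,z):=(\vp_u(y,z),z)\,,\qquad g_u:=\Phi_u^*g\,.
\end{equation}
Since $|\vp_u|=1$ on $\pd M$, the map $\Phi_u$ is a diffeomorphism of $M$ when $u$ is small in $C^1$. We only consider $u$ with $\|u\|_{C^d}\le1/C$, where $C$ is so large that $g_u$ is comparable to $g$ and satisfies~\eqref{H2} with $2A$ in place of $A$. Set
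\[
[u]_{S,\La}:=\max_{l\le d}|\nabla_{y,z}^lu|_{S+d,\La}\,.
\]
This quantity is nonincreasing in $\La$. If $[u]_{S,\La}\le1$, then Appendix~\ref{A.norms} shows that
\begin{equation}\label{coef}
|\Gamma(g_u)|_{S+d,\La}+|F(g_u)|_{S+d,\La}\le C\,.
\end{equation}

\subsection{One step}

Let $\La_{n+1}:=\La_n^{3/2}$ and $u_0:=0$. Given $u_n$, put $F_n:=F(g_{u_n})$ and $e_n:=\|F_n\|_{C^0}$. By~\eqref{rotF} we may apply Proposition~\ref{P.lin}, with the metric $g_{u_n}$ and a power of $A$ in place of $A$, to solve $\cA\xi_n=F_n$. Define $v_n$ by
\[
(\pd_u\vp_{u})|_{u=u_n}\,v_n=(\xi_n\cdot\nabla)\vp_{u_n}\,.
\]
Differentiating $|\vp_u|^2$ shows that $v_n$ is tangent to $\pd M$. The derivative of $g_u$ at $u_n$ in the direction $v_n$ is $\cL_{\xi_n}g_{u_n}$. With the operators of Lemma~\ref{L.smooth}, we set
\[
u_{n+1}:=u_n+\tilde v_n\,,\qquad\tilde v_n:=\cS_tv_n\,,\qquad t:=\La_n^{-6}\,.
\]

Let $S\ge50(d+10)$ be a multiple of $5$, and assume $[u_n]_{S,\La_n}\le1$. Interpolating between $C^0$ and $C^{10(d+10)}$ and using~\eqref{coef}, we get
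\[
\|F_n\|_{C^{d+10}}\le C\La_n^{5(d+10)}e_n^{9/10}\,.
\]
Proposition~\ref{P.lin} with index $10$ then gives $\|\xi_n\|_{C^2}\le C\La_n^{6d+60}e_n^{9/10}$. By~\eqref{S1},
\begin{equation}\label{low}
\|\tilde v_n\|_{C^l}\le C\La_n^{6l+6d+66}e_n^{9/10}\qquad\text{for each }l\,.
\end{equation}
With index $S$, the proposition gives $\|v_n\|_{C^{S/5}}\le C\La_n^{S+d}$. By~\eqref{S2},
\[
\|v_n-\tilde v_n\|_{C^2}\le C\La_n^{d+18-S/5}\,.
\]
Taylor's formula and Lemma~\ref{L.lin} now yield, with $d_1:=12d+156$,
\begin{equation}\label{error}
\begin{aligned}
e_{n+1}&\le C\big(\|F_n\|_{C^1}\|\xi_n\|_{C^1}+\|v_n-\tilde v_n\|_{C^2}+\|\tilde v_n\|_{C^2}^2\big)\\
&\le C\La_n^{d_1}\max\big\{e_n^{9/5},\La_n^{-S/5}\big\}\,.
\end{aligned}
\end{equation}

For the high derivatives, assume only that $[u_n]_{S,\La}\le1$ for some $\La\ge\La_n$. Then $|v_n|_{S,\La}\le C\La^d$. Let $w_1:=4(42d+8)$. For $l\le d$ and $w_1\le|X|\le S+d$, \eqref{S3} gives
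\begin{equation}\label{high}
\|X\nabla^l_{y,z}\tilde v_n\|_{C^0}\le C\La^{|X|+42d+6}\le C\La^{\frac54|X|-2}\,.
\end{equation}

\subsection{Convergence}

Let $l_0:=\max\{w_1+d,k+1\}$. Choose $a$ so large that
\[
\tfrac9{10}a\ge6l_0+6d+68\,,\qquad \tfrac95a-d_1-1\ge\tfrac32(a+1)\,,
\]
and then fix $S\ge9a$ as above. This determines $m$. Let $\La_0$ be a power of $A$ much larger than all the constants $C$ that occur for these indices. Choose $N$ so that $A^{-N}\le\La_0^{-a}$. In particular, $\iota'$ is as small as Proposition~\ref{P.lin} requires. We claim that
\[
[u_n]_{S,\La_n}\le\sum_{i<n}\La_i^{-1}\,,\qquad e_n\le\La_n^{-a}\,.
\]
The first inequality keeps $u_n$ in the admissible $C^d$ ball. Both hold for $n=0$ by~\eqref{H3}. If they hold for $n$, then~\eqref{low} gives $\|\tilde v_n\|_{C^{l_0}}\le C\La_n^{-2}$. We use this bound for words of weight less than $w_1$, and~\eqref{high} for the others. With $\La=\La_n$ we obtain
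\begin{equation}\label{incr}
[\tilde v_n]_{S,\La^{5/4}}\le\La_n^{-1}\,.
\end{equation}
Together with~\eqref{error}, this proves the claim for $n+1$. Hence $u_n$ converges in $C^{l_0}$ to some $u$, and $\Phi:=\Phi_u$ satisfies $F(\Phi^*g)=0$ and~\eqref{H2} with $2A$.

\subsection{Smoothness for constant rotational transform}

If $\iota'=0$, Proposition~\ref{P.lin} applies to the same sequence with any multiple $S'>S$ of $5$. The constants now depend on higher norms of the data, but not on $n$. Choose $n_0$ so that $\La_{n_0}$ exceeds them. Since $u_{n_0}$ is smooth and small in $C^d$, there is $\La'_{n_0}\ge\La_{n_0}$ with $[u_{n_0}]_{S',\La'_{n_0}}\le\frac12$. Put
\[
\La'_{n+1}:=\max\{\La_{n+1},(\La'_n)^{5/4}\}\,.
\]
The proof of~\eqref{incr}, with $S'$ and $\La=\La_n'$, shows inductively that $[u_n]_{S',\La'_n}\le1$ for $n\ge n_0$.

As $\frac54<\frac32$, we have $\La'_n=\La_n$ for large $n$. So~\eqref{error} eventually holds with $S'$ in place of $S$. Writing $e_n=\La_n^{-a_n}$, where $a_n\ge a$, we get
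\[
a_{n+1}\ge\min\big\{a_n+1,\ \tfrac23(S'/5-d_1-1)\big\}
\]
for large $n$. Since $S'$ is arbitrary, $a_n\to\infty$. By~\eqref{low}, $u_n$ converges in every $C^l$. Theorem~\ref{T.NM} is proved.\qed

\section{Thin toroidal domains have a magnetic well}\label{S.tubes}

In this section we prove Proposition~\ref{P.tubes}. Here $L=\pd_z+\iota_0\pd_\theta$, which is invertible on smooth functions with $\av f=0$. We write $\varpi:=\iota_0+\tau$ and $\kappa:=(\kappa_1,\kappa_2)$.

Let $\vp=\vp_u$ be as in~\eqref{chart} and $R:=1-\ep\kappa\cdot\vp$. The metric induced by $\Psi_\ep\circ\Phi_u$ is
\[
g=R^2dz^2+\ep^2|d\vp+\tau\vp^\perp dz|^2\,.
\]
Thus $J=\ep^2\hat J$ with $\hat J:=R\det\nabla\vp$, and
\[
GL=\ep^{-2}\frac{R^2}{\hat J}\,dz+\omega\,,\qquad\omega:=\frac{(L\vp+\tau\vp^\perp)\cdot(d\vp+\tau\vp^\perp dz)}{\hat J}\,.
\]
In particular $\sigma=\rot\omega_y$. For the pressure $s\ep^{-2}p$ the force is
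\[
F_y=-\ep^{-2}\nabla(R^2/\hat J)+(i_Ld\omega)_y-s\hat Jp'y\,.
\]
It vanishes if, for some functions $\ell(z)$ and $\Pi(y,z)$,
\begin{equation}\label{system}
\frac{R}{\det\nabla\vp}=\ell+\ep^2\Pi\,,\qquad(i_Ld\omega)_y-s\hat Jp'y=\nabla\Pi\,.
\end{equation}

\subsection{Formal solutions}

We solve~\eqref{system} in formal series
\[
u=\sum_{n\ge1}\ep^nu_n\,,\qquad\ell=1+\sum_{n\ge1}\ep^n\ell_n\,,\qquad\Pi=\sum_{n\ge0}\ep^n\Pi_n\,,
\]
with $u_n\in\cX$. At order zero $\omega=\varpi r^2(d\theta+\tau dz)$, so $\sigma=2\varpi$ and $\Pi_0=-2\varpi^2\psi-sp$.

At order $n\ge1$, the first equation prescribes $\Div u_n+\ell_n$ in terms of earlier coefficients. We choose $\ell_n(z)$ so that $\Div u_n$ has zero integral on each disk, and solve a Neumann problem to get a solution $u_n\in\cX$. We may still add to it a field $\nabla^\perp\phi$ with $\phi|_{\pd M}=0$.

The second equation can be solved for $\Pi_n$ if the coefficient of $\ep^n$ in $L\sigma+sp'\pd_\theta\hat J$ vanishes. This coefficient always has zero average. The linearization of $\rot(\hat J\omega_y)$ at $\vp=y$ is
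\[
u\mapsto\rot\big((L u+\tau u^\perp)+\varpi u^\perp\big)=L\rot u+2\varpi\Div u\,.
\]
Hence adding $\nabla^\perp\phi$ to $u_n$ changes that coefficient by $L^2\Delta\phi$. We cancel it by inverting $L^2$ and solving a Dirichlet problem on each disk. Adding a function of $\psi$ to $\phi$, we may also arrange that $\av{\rot u_n}=0$.

Truncating the series at a high enough order gives $\Phi_\ep:=\Phi_u$ with $F=O(\ep^n)$, for any given $n$.

\subsection{The first correction}

At first order we find $\ell_1=0$ and $\Div u_1=-\kappa\cdot y$. Therefore
\begin{equation}\label{first}
\hat J=1-2\ep\kappa\cdot y+O(\ep^2)\,,\qquad\sigma=2\varpi+\ep\sigma_1+O(\ep^2)\,,
\end{equation}
where
\[
\sigma_1=L\rot u_1+2\varpi\Div u_1+2\varpi\rot\big((\kappa\cdot y)y^\perp\big)=L\rot u_1+4\varpi\,\kappa\cdot y\,.
\]
Thus $\av{\sigma_1}=0$, and the solvability condition reads $L\sigma_1=2sp'\pd_\theta(\kappa\cdot y)$. It follows that $\sigma_1$ is $s$ times a fixed function, and that $u_1$ is affine in $s$.

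For $s=0$ we can compute $u_1$. Identify $\RR^2$ with $\mathbb C$ and try
\[
u_1=a_0(z)+a_1(z)|y|^2+a_2(z)y^2\,.
\]
The boundary condition, the divergence equation and $\sigma_1=0$ become, respectively,
\[
a_0+a_1+\bar a_2=0\,,\qquad a_1+2\bar a_2=-\kappa/2\,,\qquad(\pd_z-i\iota_0)(a_1-2\bar a_2)=-2i\varpi\kappa\,.
\]
So the Fourier coefficients of $a_1$ are $\big(\frac\varpi{\iota_0-n}-\frac14\big)\hat\kappa_n$. For general $s$ we conclude that
\[
\av{\kappa\cdot u_1}'=2\sum_n\Big(\frac\varpi{\iota_0-n}-\frac14\Big)|\hat\kappa_n|^2+O(s)\,.
\]
By~\eqref{system}, $\hat J=R^2/(\ell+\ep^2\Pi)$ to high order. Hence
\begin{equation}\label{well}
\begin{aligned}
\av{\hat J}'&=\ep^2\big(\av{(\kappa\cdot y)^2}-2\av{\kappa\cdot u_1}-\Pi_0\big)'+O(\ep^3)\\
&=2\ep^2\Big(\varpi^2+\sum_n\Big(1-\frac{2\varpi}{\iota_0-n}\Big)|\hat\kappa_n|^2+O(s)\Big)+O(\ep^3)\\
&=2\ep^2\big(\cW_\gamma(\iota_0)+O(s)\big)+O(\ep^3)\,.
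\end{aligned}
\end{equation}
The constant in $O(s)$ depends only on $\gamma$, $p$ and $\iota_0$.

\subsection{Positivity}

Put $\mathsf e:=(|q|^2+\ep^{-2}D^2)^{1/2}$. For small $\ep$, the formula for $g$ gives $G(Q,Q)\ge\frac12\mathsf e^2$. By~\eqref{first}, $\la_0=O(1)$, while $\la-\la_0$ and $\av{\hat J}_\theta-\av{\hat J}$ are $O(\ep^2)$ in every $C^m$. Since $\sigma_1=O(s)$, the definition~\eqref{Wc}, applied to the pressure $s\ep^{-2}p$, gives
\[
W=sp'dz+O(s\ep)+O(\ep^2)\,,\qquad c=sp'\av{\hat J}'\,.
\]
Recall that $dz(Q)=D$. Thus $|W(Q)|\le C_1s\ep\,\mathsf e$ once $\ep$ is small in terms of $s$ and the order of truncation, where $C_1$ depends only on $\gamma$, $p$ and $\iota_0$.

Let $c_1:=\min p'\,\cW_\gamma(\iota_0)>0$. By~\eqref{well}, $c\ge c_1s\ep^2$ if $s$ and then $\ep$ are small. Therefore
\[
G(Q,Q)+2hW(Q)+ch^2\ge\tfrac14\mathsf e^2+(c_1-4C_1^2s)\,s\ep^2h^2\,.
\]
For $s<c_1/(8C_1^2)$ and small $\ep$ this implies~\eqref{pointwise}. Proposition~\ref{P.tubes} is proved.\qed

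\appendix

\section{Weighted norms and smoothing operators}\label{A.norms}

The constants in this appendix do not depend on $\La$. Clearly
\[
|f|_{S,\La}\le C\|f\|_{C^S}\,,\qquad\|f\|_{C^l}\le C\La^{5l}|f|_{5l,\La}\,.
\]
By the Leibniz and chain rules, $|\cdot|_{S,\La}$ is submultiplicative up to a constant, and smooth functions of quantities bounded in this norm are again bounded. Averages and zero-mean primitives in $\theta$ or $z$ are integrals of the action of $\TT^2$ against finite measures. They are thus bounded for the seminorms $|\nabla^l_{y,z}\cdot|_{S,\La}$.

If $f$ is $\TT^2$-invariant and vanishes on the axis, then
\begin{equation}\label{divide}
\frac{f(y)}{r^2}=\int_0^1(\Delta f)(ty)\,t\log(1/t)\,dt\,.
\end{equation}
Near the axis $Z_3$ is a nonvanishing multiple of $y\cdot\nabla$, which commutes with dilations. Using~\eqref{divide} there, we get $|f/r^2|_{S,\La}\le C(|f|_{S,\La}+|\Delta f|_{S,\La})$. This also controls the derivative $f'=r^{-2}y\cdot\nabla f$ of any invariant function.

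For $0<t<\frac14$ consider the operators
\begin{equation}\label{moll}
\mathcal M_tf(y,z):=\int f\big(y+t(x-ay),\,z+tb\big)\,K(a,x,b)\,da\,dx\,db\,,
\end{equation}
where $K$ is smooth and supported in $\{1<a<2,\ |x|<1,\ |b|<1\}$. The argument of $f$ then lies in $M$. These operators are uniformly bounded on $C^0$ and on $L^2$, even if $K$ also depends smoothly on $(y,z,t)$.

Let $Y$ be a smooth vector field. Applying $Y$ to $f(\cdots)$ gives $(Yf)(\cdots)$ plus a smooth combination of the functions $t(\nabla_{y,z}f)(\cdots)=\nabla_{x,b}[f(\cdots)]$. Integrating by parts in $(x,b)$, we see that
\begin{equation}\label{comm}
[Y,\mathcal M_t]\ \text{ and }\ t\,Y\mathcal M_t\ \text{ are again operators of this type.}
\end{equation}
Their kernels are linear in $K$ and its first derivatives. If $K$ is radial in $x$ and independent of $(y,z)$, then $\mathcal M_t$ commutes with the action of $\TT^2$.

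\begin{lemma}\label{L.smooth}
There are linear operators $\cS_t$, $0<t<\frac14$, with values in $\cX$, such that for all horizontal fields $v$ tangent to $\pd M$ and all indices,
\begin{align}
\|\cS_tv\|_{C^l}&\le Ct^{-l-1}\|v\|_{C^0}\,,\label{S1}\\
\|v-\cS_tv\|_{C^2}&\le Ct^{l-1}\|v\|_{C^{l+2}}\,,\label{S2}\\
|\cS_tv|_{S+l,\La}&\le Ct^{-l-1}|v|_{S,\La}\,.\label{S3}
\end{align}
\end{lemma}

\begin{proof}
Choose kernels $K_n$ of integral one whose moments of orders $1,\dots,n$ vanish. In~\eqref{moll} take $K=K_{n(t)}$, where $n(t)\to\infty$ so slowly as $t\to0$ that $\|K_{n(t)}\|_{C^l}\le C_l/t$ for every $l$.

For $\mathcal M_t$, the bound~\eqref{S1} follows from~\eqref{comm}, and~\eqref{S2} from Taylor's formula. For~\eqref{S3}, write a word of weight at most $S+l$ as $X'X''$, where $|X''|\le S$ and $X'$ has at most $l$ letters. By~\eqref{comm} we can commute $X''$ through $\mathcal M_t$, and each letter of $X'$ costs a factor $1/t$.

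Finally, let $\mathcal Pv:=v-\phi(r)\,(y\cdot v)|_{r=1}\,y$, where the cutoff $\phi$ vanishes for $r<\frac12$ and $\phi(1)=1$. This is a projection onto the fields tangent to $\pd M$. It is bounded in all the norms above, because the trace is only differentiated in $\theta$ and $z$. We set $\cS_t:=\mathcal P\mathcal M_t$.
\end{proof}

\section{A div--curl estimate}

The next lemma is a variant of the acute angle inequality for elliptic operators~\cite{LU}. Let $H^n_y$ be the space of functions whose $y$-derivatives of order at most $n$ lie in $L^2(M)$, and let $\nabla^n$ denote the full tensor of $y$-derivatives of order $n$.

\begin{lemma}\label{L.divcurl}
Let $\hat G$ be a smooth symmetric $2\times2$ matrix on $M$ with $1/A\le\hat G\le A$. Let $q:M\to\RR^2$, and put $e:=\rot(\hat Gq)-\av{\rot(\hat Gq)}$. Suppose that the components of
\[
V:=\big(q,\ \pd_\theta q,\ \Div q,\ \av{\rot q},\ e\big)
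\]
belong to $H^n_y$. Then $q\in H_y^{n+1}$ and, with $C$ polynomial in $A$,
\[
\|\nabla^{n+1}q\|\le CI\,,\qquad I:=\|\nabla^nV\|+\sum_{l=0}^n\|\nabla^{n+1-l}\hat G\|_{C^0}\|\nabla^lq\|\,.
\]
\end{lemma}

\begin{proof}
Suppose first that $q$ is smooth. The form $(f_1,f_2)_n:=\int\nabla^nf_1\cdot\nabla^nf_2$ is invariant under $\TT^2$, so averaging is symmetric for it. Hence
\begin{equation}\label{upper}
(\rot(\hat Gq),\rot q)_n=(e,\rot q)_n+(\rot(\hat Gq),\av{\rot q})_n\le CI\big(\|\nabla^{n+1}q\|+I\big)\,.
\end{equation}

Let $v$ be one of the $n$-th derivatives of $q$, and let $\mathsf H$ be the Jacobian matrix of $-v^\perp$ in $y$. Then $\tr\mathsf H=\rot v$ and $\det\mathsf H=\det\nabla v$, and the off-diagonal entries of $\mathsf H$ differ by $\Div v$. The principal part of $\rot(\hat Gv)$ is $\tr(\mathsf K\mathsf H)$, where $\mathsf K$ is the cofactor matrix of $\hat G$. By the Cayley--Hamilton theorem,
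\[
\tr(\mathsf K\mathsf H)\tr\mathsf H=\tr(\mathsf K\mathsf H^2)+\tr\hat G\,\det\nabla v\ge\frac{|\nabla v|^2}{2A}-C|\Div v|^2+\tr\hat G\,\det\nabla v\,.
\]
We split the last term using $1=(1-r^2)+r^2$. In the first part we integrate by parts, since $\det\nabla v=\pd_1(v_1\pd_2v_2)-\pd_2(v_1\pd_1v_2)$. In the second we use $r^2\det\nabla v=\det(y\cdot\nabla v,\pd_\theta v)$. Both integrals are at most $CI\|\nabla v\|$ in absolute value. Summing over $v$ and comparing with~\eqref{upper}, we obtain the estimate.

For general $q$, apply this to $\mathcal M_tq$, with a fixed kernel of integral one that is radial in $x$. The operator $\mathcal M_t$ commutes with averaging. By~\eqref{comm}, its commutators with smooth first order operators are uniformly bounded on $H^n_y$. So $\mathcal M_tq$ is bounded in $H_y^{n+1}$, and $q\in H^{n+1}_y$. The estimate then follows by density.
\end{proof}

\end{document}
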